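\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\Spec{\operatorname{Spec}}
\newcommand\Chow{\mathrm{Chow}}
\newcommand\sO{\mathcal{O}}
\newcommand\hO{\widehat{\mathcal{O}}}
\newcommand\sF{\mathcal{F}}
\newcommand\sI{\mathcal{I}}
\newcommand\sZ{\mathcal{Z}}
\newcommand\A{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\W{\mathbb{W}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\ha{\widehat{\alpha}}
\newcommand\oT{\overline{T}}
\newcommand\ok{\overline{k}}

\begin{document}

\title[Families of cycles and divided powers]
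{Families of cycles and divided powers:\\ Representability in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X/S$ be a separated algebraic space, locally of finite presentation, and let $r\geq 0$. We describe a family of proper $r$-cycles on $X$ by the zero cycles, in the sense of divided powers, that it cuts out on $r$ equations. We prove that these families are represented by a separated algebraic space, locally of finite presentation over $S$. The characteristic and the parameter schemes are arbitrary, and $X$ need not be projective or even a scheme. For $r=0$ we recover Rydh's space of divided powers.
\end{abstract}

\maketitle

\section*{Introduction}

The classical Chow variety is built from a projective embedding. It is reduced by definition, and in positive characteristic it can change with the embedding~\cite{Nag}. Intrinsic theories of families of cycles exist under restrictions on the parameter space. Barlet~\cite{Bar} works over reduced complex spaces and Ang\'eniol~\cite{Ang} over schemes of characteristic zero. Koll\'ar~\cite{Kol96} and Suslin--Voevodsky~\cite{SV} describe families over seminormal schemes. Koll\'ar's K-flatness~\cite{Kol19} allows arbitrary bases, for divisors in flat projective families.

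In dimension zero, Rydh~\cite{R1} removed these restrictions. He defined families of zero cycles of degree $d$ by multiplicative polynomial laws, and proved that on a separated algebraic space $X/S$ they are represented by a separated algebraic space $\Gamma^d(X/S)$. In~\cite{R2} he defined relative cycles of any dimension, following Barlet, as compatible systems of zero cycles indexed by projections. As far as we know, no functor of this kind has been shown to be representable for general separated $X$ in positive dimension and arbitrary characteristic. We prove such a theorem.

\begin{main}
Let $S$ be an algebraic space, let $X\to S$ be separated and locally of finite presentation, and let $r\geq0$. The functor $\Chow_r(X/S)$ of Definition~\ref{D:functor} is an algebraic space, separated and locally of finite presentation over $S$. Moreover:
\begin{enumerate}
\item $\Chow_0(X/S)=\coprod_d\Gamma^d(X/S)$.
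\item Its geometric points are the effective $r$-cycles with proper support on the geometric fibers of $X/S$.
\item A flat family of finitely presented sheaves with proper support of pure relative dimension $r$ defines a family of cycles. In particular there is a Hilbert--Chow morphism.
\item The families in {\upshape(3)} lie in an explicit closed subspace $\Chow^\flat_r(X/S)$ with the same points. The Hilbert--Chow morphism to this subspace is an open immersion on the locus of smooth subspaces.
\end{enumerate}
\end{main}

Two limitations should be noted. For $r=0$, Rydh needs no finiteness hypothesis on $X$, whereas we need one to define the functor. Also, our definition is modeled on~\cite{Bar} and~\cite{R2}, but we do not prove that it agrees with the functors of~\cite{Ang} or~\cite{R2} over non-reduced bases. It has few axioms, and Proposition~\ref{P:closed} shows that further local identities cut out closed subspaces.

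The main steps are the following.

\subsection*{Slices}
In \S\ref{S:def} a family consists of a proper subspace $Y$, its \emph{carrier}, together with a zero cycle on each finite subspace that is locally cut out of $Y$ by $r$ equations, after any base change. As in~\cite{R1}, the carrier may be thickened without changing the family.

\subsection*{Reciprocity}
In \S\ref{S:rec} we show that the axioms force a symmetry like that of the classical resultant. It bounds how much a carrier has to be thickened when a family is deformed.

\subsection*{Finiteness}
In \S\ref{S:fin} we show that the functor commutes with filtered colimits and has closed diagonal.

\subsection*{Algebraization}
The main difficulty is that slices are local objects, so Grothendieck's existence theorem does not apply to them directly. In \S\ref{S:alg} we compactify the base of a slice and, along the boundary, \emph{link} the slice to larger ones that stay finite. The coefficients of its zero cycle then become meromorphic functions on a proper scheme.

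\subsection*{Comparison of representability techniques}
For zero cycles, \cite{R1} constructs an \'etale covering from affine pieces of $X$. A proper cycle of positive dimension lies in no affine piece, and on a non-projective space it has no Chow form. In \S\ref{S:rep} we therefore use Artin's criterion~\cite{Art}. We have no obstruction theory. Instead we deduce openness of versality from a statement about infinite products, an idea taken from Hall~\cite{Hal} and from~\cite[Tag 0CXU]{SP}. Assertions (1)--(4) are proved in \S\ref{S:further}.

\subsection*{Notation and conventions}
The integer $r$ is fixed. Strictly henselian rings are local. Prime avoidance refers to the following fact: if none of finitely many primes contains $(a)+I$, then some element of $a+I$ lies in none of them. We use the \'etale local structure of quasi-finite morphisms~\cite[18.12.1]{EGA} and the limit arguments of~\cite[\S\S8--9]{EGA} without comment.

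\tableofcontents

\section{Slices and families of cycles}\label{S:def}

We recall what is needed about zero cycles, define the functor, and show that a family is determined by slices in general position.

\subsection{Zero cycles}
Let $E\to T$ be a morphism of affine schemes. A \emph{zero cycle} $\beta$ on $E/T$ is a section of $\Gamma^\star(E/T)=\coprod_d\Gamma^d(E/T)$. Equivalently, it is a multiplicative polynomial law $N_\beta\colon\sO(E)\to\sO(T)$, locally homogeneous on $T$. Put $\chi_g(s)=N_\beta(s-g)$. We use the following facts from \cite[\S\S1--2]{R1}.
\begin{itemize}
\item[(Z1)] $\Gamma^d$ commutes with base change and preserves closed immersions and finite presentation. The ring of $\Gamma^d(E/T)$ is generated by the coefficients of the polynomials $\gamma^d(\sum\tau_jb_j)$, $b_j\in\sO(E)$. We call their values the \emph{coefficients} of $\beta$.
\item[(Z2)] Zero cycles are added by multiplying their laws. A zero cycle on $E\amalg E'$ is uniquely the sum of an \emph{$E$-part} and an $E'$-part.
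\item[(Z3)] There is a smallest closed subscheme $V(\ker\beta)$ on which $\beta$ lies, its \emph{image}. It is integral over $T$, and reduced if $T$ is. We have $\chi_g(g)\in\ker\beta$, and $N_\beta(g+j)=N_\beta(g)$ for $j\in\ker\beta$.
\item[(Z4)] The underlying set of the image, the \emph{support}, commutes with base change and is generizing over $T$. The zero locus of $N_\beta(g)$ is the projection to $T$ of the zero locus of $g$ on the support.
\end{itemize}
We also use the following density principle~\cite[11.10.10]{EGA}.
\begin{itemize}
\item[(D)] Let $T$ be smooth over a ring $A$ and let $T^\circ\subseteq T$ be open and dense in every fiber. For any $A$-module $M$, a section of $\sO_T\otimes_AM$ that vanishes on $T^\circ$ is zero.
\end{itemize}
Thus the equality of two zero cycles over $T$, or the fact that one lies on a given closed subscheme, can be checked over $T^\circ$.

\subsection{The functor $\Chow_r(X/S)$}

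\begin{definition}
Let $\Spec A$ be an affine $S$-scheme. A \emph{carrier} over $A$ is a closed subspace $Y\subseteq X_A$, proper and of finite presentation over $A$, whose fibers are empty or of pure dimension $r$. A \emph{slice} of $Y$ over an affine $A$-scheme $T$ is a closed subspace $E\subseteq Y_T$, finite over $T$, which in an \'etale neighborhood of each of its points is the zero scheme in $Y_T$ of $r$ functions.
\end{definition}

Neither carriers nor slices are assumed to be flat.

\begin{definition}\label{D:functor}
A \emph{rule} $\alpha$ on $Y$ assigns to every slice $(T,E)$ a zero cycle $\alpha(E)$ on $E/T$, such that
\begin{itemize}
\item[(F1)] $\alpha(E_{T'})=\alpha(E)_{T'}$ for every $T'\to T$;
\item[(F2)] $\alpha(E\amalg E')=\alpha(E)+\alpha(E')$ for disjoint slices.
\end{itemize}
It is a \emph{family of $r$-cycles} if in addition
\begin{itemize}
\item[(F3)] the support of $\alpha(E)$ is all of $E$.
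\end{itemize}
A rule on $Y$ induces the rule $E'\mapsto\alpha(E'\cap Y)$ on any carrier $Y'\supseteq Y$. Call $Y'$ a \emph{thickening} of $Y$ if it has the same underlying set. Two families are \emph{equivalent} if they induce the same rule on a common thickening of their carriers. We let $\Chow_r(X/S)(A)$ be the set of equivalence classes, and say that $Y$ \emph{carries} a class if the class has a representative on $Y$.
\end{definition}

Every slice descends to a finitely presented $A$-algebra, so the rules on $Y$ form a set. We regard an \'etale sheaf on affine $S$-schemes as a sheaf on all $S$-schemes.

The definition commutes with base change on $S$, and all our assertions are \'etale local on $S$. Since carriers are proper, an open subspace of $X$ defines an open subfunctor. When $S$ is affine, any two families over $A$ lie in a quasi-compact open subspace of $X$. By noetherian approximation we may therefore make the following standing assumption:
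\begin{quote}
$S=\Spec\Lambda$ with $\Lambda$ finitely generated over $\mathbb Z$, and $X$ is separated and of finite type over $S$.
\end{quote}
We write $F=\Chow_r(X/S)$.

\subsection{Local form of slices}\label{SS:local}
A \emph{chart} is an \'etale morphism $U\to X$ with $U$ affine. Put $Y_U=Y\times_XU$, and for $f\in\sO(U_T)^r$ let $V(f)\subseteq(Y_U)_T$ be the zero scheme.

Let $T=\Spec R$ with $R$ strictly henselian, and let $z$ be an isolated point of the closed fiber of $V(f)$. The connected component of $V(f)$ through $z$ is finite over $R$. Its closed fiber is unramified and universally injective over $Y_R$, so by Nakayama's lemma the component embeds in $Y_R$. It is a slice, which we denote by $[f]_z$. We put $[f]_z=\emptyset$ if $z\notin V(f)$.

Conversely, a connected slice over $R$ is strictly henselian. It therefore lifts to any chart through its closed point and has the form $[f]_z$. Two tuples define the same slice at $z$ exactly when they differ by an invertible matrix over the local ring of $(Y_U)_R$ at $z$. These descriptions spread out to \'etale neighborhoods. In particular a slice lifts, \'etale locally on $T$, to any thickening of $Y$. Hence equivalence of families can be tested on any common thickening.

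\begin{lemma}\label{L:sheaf}
$F$ is an \'etale sheaf.
\end{lemma}
\begin{proof}
Let $A\to A'$ be \'etale and faithfully flat, and take a family with carrier $Y'$ over $A'$ whose two pull-backs agree. The set $|Y'|$ descends to a closed subset of $X_A$ with quasi-compact complement. This is the zero set of an ideal of finite type. A power of that ideal defines a carrier $Y$ with $Y_{A'}\supseteq Y'$. For every slice $E$ of $Y$, the zero cycle on $E_{A'}$ descends uniquely.
\end{proof}

\subsection{Mobile slices}
A slice $(T,E)$ is \emph{mobile} if $T\to\Spec A$ and $E\to Y$ are smooth. In that case, for each point $s$ of $\Spec A$, every irreducible component of $E_s$ dominates a component of $T_s$, by Krull's theorem, and a component of $Y_s$.

Let $U$ be a chart and $W=\{1,w_1,\dots,w_m\}\subseteq\sO(U)$. Let $\W=\A_A^{r(m+1)}$ be the space of $r$-tuples of linear combinations of $W$, with tautological tuple $\Phi$. Solving for the constant terms gives
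\[V(\Phi)\cong Y_U\times\A^{rm}.\]
A \emph{universal slice} is a slice over an \'etale $\W$-scheme $T$ given by an open subscheme of $V(\Phi)_T$. Such a slice is mobile. By \S\ref{SS:local}, every slice is \'etale locally on its base a disjoint union of pull-backs of universal slices. Here the charts may be taken from any fixed covering, and $W$ as large as we like.

\begin{lemma}\label{L:extension}
Let $Y$ be a carrier over $A$ and $A'$ an $A$-algebra. Suppose that for every mobile slice $(T,E)$ of $Y$ we are given a zero cycle on $E_{A'}/T_{A'}$, and that {\upshape(F1)} and {\upshape(F2)} hold among mobile slices. Then these data extend uniquely to a rule on $Y_{A'}$. It is a family if the given zero cycles have full support.
\end{lemma}
\begin{proof}
Let $R$ be a strictly henselian $A'$-algebra, and let a connected slice over $R$, with closed point $z$, be the pull-back of two mobile slices $(T_1,E_1)$ and $(T_2,E_2)$. By \'etale descent it is enough to show that the two pulled back zero cycles agree.

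After \'etale localization, $E_i$ is defined near $z$ by a tuple $f^{(i)}$ on one and the same chart $U$. Write $R=P/I$ with $P$ a polynomial algebra over $\sO(T_1\times_AT_2)$. Multiply the two tuples by matrices over $\sO(Y_U)\otimes_AP$, invertible at $z$, so that they become congruent modulo $I$. Then
\[f^{(2)}=f^{(1)}+\textstyle\sum_ka_kg_k\]
with $a_k\in I$ and $r$-tuples $g_k$. Only finitely many variables are involved, so we may replace $P$ by a smooth $A$-algebra.

Take new variables $s_k$ and an $r$-tuple $s_0$ of new variables. The tuple $f^{(1)}+\sum s_kg_k+s_0$ defines at $z$ a mobile slice over an \'etale neighborhood in $\Spec P[s]$. Along the sections $s=0$ and $(s_k,s_0)=(a_k,0)$ it restricts to the pull-backs of $E_1$ and $E_2$, which are mobile. The two sections agree on $\Spec R$, so (F1) gives the claim.
\end{proof}

The \emph{length} and the \emph{degree} of a slice $E$ at a geometric point are the length of the component of the geometric fiber through that point and the degree of $\alpha$ on that component.

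\begin{lemma}\label{L:general}
Let $\alpha$ be a family on $Y$.
\begin{enumerate}
\item There are $d,\ell\geq1$ such that every geometric point of $Y$ lies on a slice of degree $\leq d$ at that point, and on a slice of length $\leq\ell$ at that point. This property of $d$ depends only on the geometric fibers of $\alpha$, and that of $\ell$ only on $Y$.
\item For any such $d$ (resp.\ $\ell$), any chart and all large $W$, every universal slice has degree $\leq d$ (resp.\ length $\leq\ell$) at all points over a fiberwise dense open subset of its base.
\end{enumerate}
\end{lemma}
\begin{proof}
The points of $V(\Phi)$ that are isolated in their fiber over $\W$ and have degree $\leq d$ form an open set. Indeed, near such a point we have a universal slice, whose total degree is locally constant. The image of this open set in $Y_U$ is open. These images increase with $W$ and $d$, and they cover $Y_U$ because every geometric point has a system of parameters. Quasi-compactness gives (1).

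For $d$ as in (1) and large $W$, the open set thus meets every fiber of $V(\Phi)\to Y_U$. These fibers are irreducible, so its complement is nowhere dense in each fiber over $A$. In a universal slice $(T,E)$ the image of the complement is then closed and fiberwise nowhere dense in $T$. The same argument applies to the length, which is upper semicontinuous.
\end{proof}

Properness plays no role in this proof, so the lemma also applies to quasi-compact open subspaces of $Y$.

\begin{lemma}[Additivity]\label{L:add}
Let $f'=(f_2,\dots,f_r)$. Over a strictly henselian ring $R$, suppose that $[f_1g_1,f']_z$ is defined. Then, as zero cycles on the chart,
\[\alpha[f_1g_1,f']_z=\alpha[f_1,f']_z+\alpha[g_1,f']_z.\]
\end{lemma}
\begin{proof}
We may assume that $f_1$ and $g_1$ vanish at $z$. Replace them by $f_1-s$ and $g_1-s'$, over an \'etale neighborhood of the origin in $\Spec R[s,s']$. The slice on the left is then the union of the two on the right. Their intersection is quasi-finite over the $s$-line, so they are disjoint over a fiberwise dense open set. Apply (F2) and (D), and put $s=s'=0$.
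\end{proof}

\section{Reciprocity and carriers}\label{S:rec}

We show that a family is carried by any thickening of its support on which all its zero cycles lie. This is clear for $r=0$, so let $r\geq1$ in the next two proofs.

\subsection{Reciprocity}

\begin{proposition}\label{P:rec}
Let $\alpha$ be a family, $R$ a strictly henselian ring, $E=[f_1,f']_z$ a non-empty slice over $R$, and $g\in\sO(U_R)$. Assume that
\begin{itemize}
\item[$(*)$] on no reduced irreducible component through $z$ of the geometric closed fiber of $V(f')$ is $g-g(z)$ a scalar multiple of $f_1$.
\end{itemize}
Then, \'etale locally on $\Spec R[s]$, there is a slice $G$, open in $V(g-s,f')$, with $G\cap V(f_1)=E\cap V(g-s)$. For any such $G$, the elements $N_{\alpha(G)}(f_1)$ and $\chi_g(s)=N_{\alpha(E)}(s-g)$ generate the same ideal.
\end{proposition}
\begin{proof}
Let $Q=\A^1_R\times\PP^1$ with coordinates $s$ and $[\lambda_0:\lambda_1]$. Locally on $\PP^1$ put $a=\lambda_0f_1+\lambda_1(g-s)$, and choose $b$ so that $(a,b)$ differs from $(f_1,g-s)$ by an invertible matrix over $\sO_{\PP^1}$. Let $K=E_Q\cap V(g-s)\cong E\times\PP^1$. It is finite over $Q$ and open in $V(a,b,f')$.

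The points of $K$ at which $V(a,f')\to Q$ is quasi-finite form an open set. By $(*)$ it contains the closed fiber of $K$ over $R$, and so by properness it is all of $K$. Hence, \'etale locally on $Q$, there is a slice $G$, open in $V(a,f')$, with $G\cap V(b)=K$.

Over a strictly henselian ring, two choices of $G$ differ by components on which $b$ is invertible. Two choices of $b$ differ on $G$ by a unit of the base. The ideals generated by $N_{\alpha(G)}(b)$ therefore glue to a locally principal closed subscheme $\Delta\subseteq Q$.

By (F3) and (Z4), $\Delta$ has the same underlying set as $V(\chi_g)\times\PP^1$. Thus $\Delta$ is finite over $\PP^1_R$. It is also flat, being locally defined by one equation that is non-zero on the fibers of $Q\to\PP^1_R$. So $\Delta$ is defined by a monic polynomial in $s$ with coefficients in $H^0(\PP^1_R,\sO)=R$. Its restrictions to $[1:0]$ and $[0:1]$ are therefore equal. At the first point we may take $G=E$ and $b=g-s$, and at the second $b=f_1$.
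\end{proof}

\subsection{Bounding the carrier}

\begin{proposition}\label{P:carrier}
Let $Y'$ be a thickening of $Y$ and $\alpha$ a family on $Y'$. If every $\alpha(E)$ lies on $Y$, then $Y$ carries $\alpha$.
\end{proposition}
\begin{proof}
We show that $\alpha[f]_z$ does not change when a function $j$ from the ideal of $Y$ is added to one entry of $f$, say $f_1$. Put $E=[f_1,f']_z$ and $E'=[f_1+j,f']_z$. Since $j$ is nilpotent on $Y'$, these have the same underlying set.

Let $g$ satisfy $(*)$. A slice $G$ as in Proposition~\ref{P:rec} computes the same ideal as any other slice that has the same intersection with $V(f_1)$ as a set. So the same $G$ can be used for $E$ and for $E'$. As $j\in\ker\alpha(G)$, we have $N_{\alpha(G)}(f_1)=N_{\alpha(G)}(f_1+j)$. The characteristic polynomials of $g$ for $\alpha(E)$ and $\alpha(E')$ thus generate the same ideal. They are monic, so they are equal.

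Now let $g$ be arbitrary. On each component in $(*)$ the function $f_1$ is non-constant, so $g+f_1^n$ violates $(*)$ there for at most one $n\geq2$. Since $f_1$ lies in the kernels of both $\alpha(E)$ and $\alpha(E')$, we may replace $g$ by $g+f_1^n$. The characteristic polynomials of $g$ therefore always agree. This holds over all strictly henselian rings, so $\alpha(E)=\alpha(E')$.

Invertible matrices lift from $Y$ to $Y'$, so $\alpha(E)$ depends only on $E\cap Y$. Every slice of $Y$ is \'etale locally of this form, and we obtain a family on $Y$ by descent.
\end{proof}

\begin{corollary}\label{C:thick}
Let $\alpha\in F(A)$, let $d$ be as in Lemma~\ref{L:general}, and let $\fn\subseteq A$ be an ideal with $\fn^\nu=0$. Let $Y=V(\sI)$ be a carrier with the same underlying set as $\alpha$, such that $\sI$ is generated by $q\geq1$ elements on each chart of a covering. If the zero cycles of $\alpha_{A/\fn}$ lie on $Y$, then $V(\sI^{qd\nu})$ carries $\alpha$.
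\end{corollary}
\begin{proof}
Represent $\alpha$ on a thickening of $V(\sI^{qd\nu})$. Let $\beta=\alpha(E)$ have degree $e\leq d$, and let $g$ be a section of $\sI$. Then $\chi_g(s)\equiv s^e$ modulo $\fn$. By (Z3), $g^e\in\fn\sO(E)+\ker\beta$, and so $g^{d\nu}\in\ker\beta$. Thus $\beta$ lies on $V(\sI^{qd\nu})$. By Lemma~\ref{L:general} and (D), the same holds for all universal slices with $W$ large, and hence for all slices. Apply Proposition~\ref{P:carrier}.
\end{proof}

\section{Finiteness properties}\label{S:fin}

This section verifies those conditions of Artin's criterion that involve no algebraization.

\subsection{Filtered colimits}
We begin with a remark. Two families over $A$ induce rules on the carrier defined by the product of the ideals of their carriers. The families become equal over an $A$-algebra exactly when these rules do, because equal rules have equal supports.

\begin{proposition}\label{P:limit}
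If $A_0\subseteq A$, then $F(A_0)\to F(A)$ is injective. The functor $F$ commutes with filtered colimits of $\Lambda$-algebras.
\end{proposition}
\begin{proof}
For a mobile slice $(T,E)$ over $A_0$, the map $\sO(T)\to\sO(T_A)$ is injective. With the remark above, this proves the first assertion. Finitely generated $\Lambda$-algebras are finitely presented, so the second assertion follows once we know that every family $(Y,\alpha)$ over $A$ comes from a finitely generated subalgebra.

Descend $Y$ to a carrier $Y_0$ over such a subalgebra $A_0$. Fix a finite covering by charts, generators of the ring of each chart, and an integer $\ell$ for $Y_0$ as in Lemma~\ref{L:general}. For each chart let $W_1$ be the set of monomials of degree $\leq(r+1)\ell$ in the generators.

Let $[f]_z$ be a slice of length $\leq\ell$ over a strictly henselian ring $R$, with ideal $\fq$ in the local ring $\sO$ at $z$. The algebra $\sO/\fq^2$ is finite over $R$, and its closed fiber has dimension at most $(r+1)\ell$ over the residue field. So it is spanned by $W_1$. By Nakayama's lemma, we can replace $f$ by a tuple of $R$-linear combinations of $W_1$ without changing $\fq$.

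For $W=W_1$ the quasi-finite locus of $V(\Phi)\to\W$ is quasi-compact. Hence there are finitely many universal slices $(T_i,E_i)$ of $Y_0$ such that every connected slice of length $\leq\ell$ over a strictly henselian ring is a component of a pull-back of some $E_i$. Enlarge $A_0$ so that each $\alpha((E_i)_A)$ descends to a zero cycle $\beta_i$ over $T_i$. The complement of the support of $\beta_i$ is quasi-compact and becomes empty over $A$. After enlarging $A_0$ again, it is empty.

Now let $(T,E)$ be a universal slice of $Y_0$ with $W$ large, and let $T^\circ\subseteq T$ be the open set over which the length is $\leq\ell$. \'Etale locally on $T^\circ$, the cycle $\alpha(E_A)$ is a sum of parts of pull-backs of the $\beta_i$. So the images of its coefficients in $\sO(T)\otimes_{A_0}(A/A_0)$ vanish on $T^\circ$. By Lemma~\ref{L:general} and (D) they vanish. This includes the coefficients of $N(s)$, which record the degree. Thus $\alpha(E_A)$ descends to $T$. The support of the descended cycle is closed and contains $E_{T^\circ}$, which is dense in $E$.

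It follows that $\alpha$ descends to $A_0$, with full support, on all mobile slices of $Y_0$. Conditions (F1) and (F2) hold there by the injectivity of $\sO(T)\to\sO(T_A)$. Lemma~\ref{L:extension} concludes the proof.
\end{proof}

\subsection{Closed conditions and the diagonal}

\begin{proposition}\label{P:closed}
Let $Y$ be a carrier over a noetherian ring $A$. Suppose that every slice $(T,E)$ is assigned a closed subscheme $C(E)\subseteq T$, compatibly with base change, and that $C(E\amalg E')=C(E)\cap C(E')$. Say that $E$ \emph{satisfies $C$} if $C(E)=T$. Then the $A$-algebras $A'$ such that all slices of $Y_{A'}$ satisfy $C$ are the points of a closed subscheme of $\Spec A$.
\end{proposition}
\begin{proof}
The question is \'etale local on $\Spec A$.

\textbf{I)} \emph{Choice of slices.} We claim that, \'etale locally near a point $s$, there are finitely many charts $U$, tuples $x\in\sO(U_A)^r$ and slices $E$ over $A$, open in $V(x)$, with the following property. Every irreducible component of every geometric fiber of $Y$ is dominated by a component of the corresponding fiber of some $Y_U$ that meets $E$.

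We construct them over the strict henselization at $s$ and spread out. On each component of $Y_s$ choose a closed point $z$, a chart $U$ and a system of parameters $x$ at $z$. There are an \'etale $B\to\A^r_A$ with a section over the origin, and an open neighborhood $Y'$ of $z$ in $Y_U\times_{\A^r}B$ that is finite over $B$ and has no other point in the fiber of $z$. By \cite[15.6.5]{EGA} we may shrink $B$ so that its geometric fibers are irreducible. Let $E$ be the fiber of $Y'$ over the section. Each component of a geometric fiber of $Y'$ has dimension $r$, so it surjects onto the fiber of $B$ and meets $E$. Finally, the complement in $Y$ of the images of all the $Y'$ is proper and has fiber dimension $<r$ at $s$, hence also near $s$. This proves the claim.

\textbf{II)} \emph{The closed subscheme.} For large $W$, each $x$ is a section of $\W$. The slice $E$ extends uniquely to an open subscheme of $V(\Phi)$ over every infinitesimal neighborhood of this section. These neighborhoods are finite free over $A$, so it is a closed condition on $\Spec A$ that all the extensions satisfy $C$. Assume that they do. It remains to prove that all mobile slices satisfy $C$. This can be checked after base change to Artin local rings with algebraically closed residue field, so let $A$ be such a ring.

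\textbf{III)} \emph{Conclusion.} Let $\Omega$ be the strict henselization of $\W$ at its generic point. A point $w$ of $V(\Phi)_\Omega$ lies over the generic point of $Z\times\A^{rm}$ for a component $Z$ of $Y_U$. Two points with the same $Z$ are Galois conjugate. So whether $[\Phi]_w$ satisfies $C$ depends only on $Z$.

The slice $E$ extends to a universal slice over a connected \'etale neighborhood of $x$. This extension satisfies $C$ by Krull's intersection theorem and (D). Its generic fiber contains a point $w$ for every $Z$ that meets $E$. So $[\Phi]_w$ satisfies $C$ for all such $Z$ and all large $W$.

Let $(T,E')$ be mobile. By (D) it is enough to treat the components of $E'$ over the strict henselizations of the generic points of $T$. Each has the form $[f]_z$, with $z$ over the generic point of a component $Z$ that meets some $E$. It is the pull-back of a universal slice whose generic fiber only has points $w$ belonging to $Z$. That slice satisfies $C$ generically, and so by (D) everywhere.
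\end{proof}

\begin{corollary}\label{C:diag}
The diagonal of $F$ is represented by closed immersions.
\end{corollary}
\begin{proof}
By Proposition~\ref{P:limit} it is enough to consider two families over a noetherian ring. View them as rules on a common carrier, and let $C(E)$ be the locus where their zero cycles on $E$ agree.
\end{proof}

\subsection{Gluing along thickenings}

\begin{proposition}\label{P:RS}
Let $A=A_1\times_{A_0}A_2$, where $A_2\to A_0$ is surjective with nilpotent kernel. Then $F(A)=F(A_1)\times_{F(A_0)}F(A_2)$.
\end{proposition}
\begin{proof}
Injectivity follows from $A\subseteq A_1\times A_2$. Let $(Y_i,\alpha_i)$, $i=1,2$, be compatible families. The spaces $X_A$ and $X_{A_1}$ have the same underlying set. As in Lemma~\ref{L:sheaf}, there is a carrier $Y$ over $A$ such that $Y_{A_i}$ is a thickening of $Y_i$ for $i=1,2$. For a mobile slice $(T,E)$ of $Y$, flatness gives $\sO(T)=\sO(T_{A_1})\times_{\sO(T_{A_0})}\sO(T_{A_2})$. So the two zero cycles glue, with full support. Apply Lemma~\ref{L:extension}.
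\end{proof}

\section{Algebraization}\label{S:alg}

We prove two effectivity statements, one for formal families and one for products of first-order deformations. Both rest on the following construction.

\subsection{Linking a slice}
Let $Y$ be a carrier over a noetherian ring $A$, and let $(T,E)$ be a slice with $T$ of finite type over $A$.

\begin{definition}
A \emph{linking} of $E$ consists of:
\begin{enumerate}
\item a proper $A$-scheme $\oT$ and an effective Cartier divisor $D$ with complement $T$;
\item an affine \'etale covering $B\to\oT$ on which $D$ has an equation $\pi$;
\item finitely many $h_k\in\sO(B)$ with $B_\pi=\bigcup_kB_{h_k}$, and slices $G_k$ over $B$, such that over $B_{h_k}$ the pull-back of $E$ is open and closed in $G_k$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{L:link}
Linkings exist.
\end{lemma}
\begin{proof}
Start with a projective closure of $T$. By \cite[Cor.~5.7.10]{RG}, a morphism of finite type that is quasi-finite over an open set has quasi-finite strict transform under a suitable blow-up with center outside that set. Blowing up the boundary as well, we obtain $(\oT,D)$ such that the closure $\overline E$ of $E$ in $Y\times_A\oT$ is quasi-finite over $\oT$. Being proper, it is finite.

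Let $R$ be a strict local ring of $\oT$ and $\fp$ a prime of $R_\pi$. Consider a component of $\overline E_R$, with closed point $z$ and ideal $\fq$ in the local ring of $(Y_U)_R$ at $z$. At each of the finitely many points of this component over $\fp$, the ideal $\fq$ is generated by $r$ elements. By the Chinese remainder theorem, a single tuple $g\in\fq^{\oplus r}$ generates it at all of them.

In the closed fiber, $\fq^2$ is primary to the maximal ideal. By prime avoidance we can add elements of $\fq^2$ to $g_1,\dots,g_r$ in turn so that $g$ becomes a system of parameters of the closed fiber. It still generates $\fq$ at the points over $\fp$.

Put $G=\coprod_z[g]_z$. This slice contains $\overline E_R$, and $\overline E_R$ is open and closed in $G$ over $R_h$ for some $h\in\pi R\setminus\fp$. Finitely many such $h$ cover $\Spec R_\pi$. Spread these data out to an \'etale neighborhood, and take the disjoint union of finitely many neighborhoods covering $\oT$.
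\end{proof}

\subsection{The support of a formal family}\label{SS:formal}
In this subsection and the next, $(A,\fm)$ is a complete noetherian local $\Lambda$-algebra with finite residue field $k$, and $\alpha_n\in F(A/\fm^{n+1})$ is a compatible sequence. Let $Z_0\subseteq X_k$ be the underlying set of $\alpha_0$. The carriers of the $\alpha_n$ are not given in a compatible way, and our first task is to find a common one.

A \emph{test ring} is a complete noetherian local ring $R$ with residue field $\ok$ and a local homomorphism $A\to R$. Let $V$ be of finite type over $A$ or over a test ring. For a $\ok$-point $p$ of the closed fiber, let $\hO_{V,p}$ be the completed strict local ring, which is a test ring. If $V$ is affine, let $\hO(V)$ be the completion of $\sO(V)$ along the closed fiber. The maps $\hO(V)\to\hO_{V,p}$ are jointly faithfully flat. They are regular, because adic completions of quasi-excellent rings are quasi-excellent (Gabber, see~\cite{KS}).

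Let $R$ be a test ring, $f\in\sO(U_R)^r$ and $z\in U(\ok)$ a point of $Z_0$. Call $f$ a \emph{system of parameters at $z$} if it defines a map from $Z_0$ to $\A^r$ that is quasi-finite at $z$. If also $f(z)=0$, the zero cycles $\alpha_n[f]_z$ over $R/\fm_R^{n+1}$ have a limit $\ha[f]_z$, a zero cycle on $U_R/R$.

For any system of parameters $f$ at $z$, lift $f(z)$ to $c\in R^r$ and consider $\ha[f-c-t]_z$ over $R[[t]]=R[[t_1,\dots,t_r]]$. Its image is local and finite over $R[[t]]$, and hence a closed subscheme of $\Spec\hO_{U_R,z}$. Let
\[Z_f\subseteq\Spec\hO_{U_R,z}\]
be its support. These sets have the following properties.
\begin{itemize}
\item[(a)] They commute with change of test ring and with \'etale maps of charts. They do not depend on $c$, and do not change under $\mathrm{GL}_r(R)$.
\item[(b)] $Z_f$ is finite and generizing over $R[[t]]$, and its closed fiber over $R$ is $Z_0$. If $R$ is a domain, all its components have dimension $\dim R+r$.
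\item[(c)] Let $T$ be affine and of finite type over $A$ or over a test ring, and let $f\in\sO(U_T)^r$ be a system of parameters at a $\ok$-point $p$ of $U_T$. Then $p$ has an affine \'etale neighborhood $V$ such that the sets $Z_f\subseteq\Spec\hO_{V,p'}$, for all $\ok$-points $p'$ of $V$, are the inverse images of one closed subset of $\Spec\hO(V)$.
\end{itemize}
In (c), $Z_f$ is formed over the completed strict local ring of $T$, and is empty away from $Z_0$. Properties (a) and (b) follow from (Z4). For (c), choose an \'etale $B\to\A^r_T$ and an affine open $V\subseteq U_T\times_{\A^r_T}B$ on which the inverse image of $Z_0$ is finite over $B$ and embeds in $X\times B$. The $\alpha_n$ give a zero cycle on $V$ over $\hO(B)$. Its image is finite over $\hO(B)$, so it is closed in $\Spec\hO(V)$. It induces the sets $Z_f$ by (F1), (F2) and (Z4).

Regular homomorphisms preserve radical ideals. Hence any collection of closed subsets of the $\Spec\hO_{V,p}$ that is \'etale locally as in (c) defines a coherent ideal on the formal completion of $V$.

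\begin{lemma}\label{L:indep}
The set $Z_f$ does not depend on the system of parameters $f$ at $z$.
\end{lemma}
\begin{proof}
By (a) we may assume that $R$ is a domain and that our tuples vanish at $z$. Write $\hO=\hO_{U_R,z}$.

First consider $(f_1,f')$ and $(g,f')$ such that $(\lambda_0f_1+\lambda_1g,f')$ is a system of parameters at $z$ for every $\lambda\in\PP^1(\ok)$. Since $\PP^1$ is proper, this remains true at all points of $Z_0$ in an affine open neighborhood of $z$. By (a) and (c), the sets attached to this pencil define a coherent ideal on the formal completion of the product of that neighborhood with $\PP^1$. Grothendieck's existence theorem then gives a closed subset $\sZ\subseteq\PP^1_{\hO}$ whose completions at the closed points are those sets.

By (b), applied to the test rings $R[[u]]$ at the closed points of $\PP^1_R$, every irreducible component $\sZ_i$ of $\sZ$ has dimension $\dim R+r+1$. The image $Z_i$ of $\sZ_i$ in $\Spec\hO$ is closed, and its closed fiber over $R$ lies in $Z_0$. Thus $\dim Z_i\leq\dim R+r$, which forces $\sZ_i=\PP^1_{Z_i}$. The restrictions of $\sZ$ to $[1:0]$ and $[0:1]$ are therefore equal, that is, $Z_{(f_1,f')}=Z_{(g,f')}$.

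Now let $f$ and $\tilde f$ be arbitrary. By prime avoidance choose $g_1,\dots,g_r$ in turn, vanishing at $z$, so that $(g_1,\dots,g_i,f_{i+1},\dots,f_r)$ and $(g_1,\dots,g_i,\tilde f_{i+1},\dots,\tilde f_r)$ are systems of parameters. At each step replace $g_i$ by a high power. In the local ring of $Z_0$ modulo the other $r-1$ entries, $g_i$ then lies in $f_i\fm_z$, respectively $\tilde f_i\fm_z$. Each exchange is now of the kind treated above, so $Z_f=Z_g=Z_{\tilde f}$.
\end{proof}

\begin{proposition}\label{P:formalcarrier}
There is a carrier $Y$ over $A$ whose reductions carry all the $\alpha_n$. For every slice $G$ of $Y$ over a test ring, the limit $\ha(G)$ of the zero cycles $\alpha_n(G)$ has support $G$.
\end{proposition}
\begin{proof}
By Lemma~\ref{L:indep} and (c), the sets $Z_x$ for local systems of parameters $x$ defined over $A$ give a coherent ideal on the formal completion of $X_A$. Its zero set $Z_0$ is proper. By the existence theorem for algebraic spaces \cite[Ch.~V, \S6]{Knu}, it comes from a proper closed subspace $Y=V(\sI)$ of $X_A$. By (a) and the lemma, $Z_f$ is the inverse image of $|Y|$ for every test ring and every $f$. Putting $t=0$, we see that $\ha[f]_z$ has the same support as the slice $[f]_z$ of $Y$.

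The fibers of $Y$ have dimension $\leq r$ by semicontinuity. Let $y$ be a generic point of a fiber $Y_s$. It specializes to a closed point of $Z_0$, and so lifts to some $Z_x$. The map $Z_x\to\A^r_A$ is generizing by (b). Hence a generization of the lift maps to the generic point of $\A^r_s$. This generization still lies over $y$, so $y$ has transcendence degree $r$ over $\kappa(s)$. Thus $Y$ is a carrier.

Let $\fn$ be the nilradical of $A$. The completed strict local rings of $\W_{A/\fn}$ are reduced test rings. Over them $\ha[\Phi]_z$ has reduced image by (Z3), and so lies on $Y$. It follows that the zero cycles of $\alpha_n$ modulo $\fn$ lie on $Y$, first for universal slices and then for all. In Corollary~\ref{C:thick} the integers $q$, $d$ and $\nu$ can be chosen independently of $n$. Replace $Y$ by $V(\sI^{qd\nu})$.
\end{proof}

\subsection{Effectivity of formal families}
Fix $Y$ as in Proposition~\ref{P:formalcarrier}. The axioms (F1) and (F2) for the $\alpha_n$ say nothing directly about the non-closed points of a test ring. The next lemma fills this gap.

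\begin{lemma}\label{L:locality}
Let $G$ and $G'$ be slices over a test ring $R$, and let $\Omega$ be the strict henselization of $R$ at some prime. If $E$ is open and closed in both $G_\Omega$ and $G'_\Omega$, then the $E$-parts of $\ha(G)_\Omega$ and $\ha(G')_\Omega$ agree.
\end{lemma}
\begin{proof}
We may assume that $E$ is connected. The image of its closed point in $Y_R$ has a unique specialization in the closed fiber. So we may take $G=[f]_z$ and $G'=[\tilde f]_z$ on the same chart. Let $\sO$ be the local ring of $(Y_U)_R$ at $z$, and let $\fp\subseteq\sO$ be the image of the closed point of $E$. By flatness, $f$ and $\tilde f$ generate the same ideal of $\sO_\fp$. Let $\fq$ be its inverse image in $\sO$.

Choose $g_1,\dots,g_r\in\fq$ in turn so that the tuples
\[(g_1,\dots,g_i,f_{i+1},\dots,f_r)\quad\text{and}\quad(g_1,\dots,g_i,\tilde f_{i+1},\dots,\tilde f_r)\]
generate $\fq_\fp$ and are systems of parameters of the closed fiber. For the first requirement, $g_i$ only has to avoid at most two hyperplanes of $\fq\otimes\kappa(\fp)$. The second is then achieved by adding an element of $\fq^2$, using prime avoidance. This reduces us to tuples $(f_1,f')$ and $(\tilde f_1,f')$ that differ in one entry.

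There are $u,\tilde u\notin\fp$ with $uf_1\equiv\tilde u\tilde f_1$ modulo $(f')$. We may replace $(u,\tilde u)$ by $(u+c\tilde f_1,\tilde u+cf_1)$ for any $c\in\sO$. By prime avoidance we can thus assume that $u$ lies in no minimal prime of the closed fiber of $\sO/(f')$. The slices $[uf_1,f']_z$ and $[\tilde u\tilde f_1,f']_z$ are then defined and equal. Lemma~\ref{L:add} passes to the limit and gives
\[\ha[f_1,f']_z+\ha[u,f']_z=\ha[\tilde f_1,f']_z+\ha[\tilde u,f']_z.\]
The second term on each side has no point over $\fp$. Taking the parts at the closed point of $E$ proves the lemma.
\end{proof}

\begin{theorem}\label{T:eff}
There is a family $\alpha\in F(A)$ inducing every $\alpha_n$.
\end{theorem}
\begin{proof}
Let $(T,E)$ be a slice of $Y$ with $T$ of finite type over $A$, and choose a linking. The $\alpha_n$ give zero cycles $\ha(G_k)$ over $\hO(B)$. Restrict $\ha(G_k)$ to $\hO(B)_{h_k}$ and take its $E$-part. By Lemma~\ref{L:locality} these parts agree on overlaps. They therefore define a $T$-morphism
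\[\theta\colon\Spec\hO(B)_\pi\to\Gamma^\star(E/T).\]
Put $B_2=B\times_{\oT}B$, which is affine. By the same lemma, the two pull-backs of $\theta$ to $\hO(B_2)_\pi$ agree.

Apply the theorem on formal functions to the sheaves $\sO(nD)$ on the proper $A$-scheme $\oT$, and take the colimit over $n$. This gives an exact diagram
\[\sO(T)\longrightarrow\hO(B)_\pi\rightrightarrows\hO(B_2)_\pi.\]
So $\theta$ comes from a unique zero cycle $\alpha(E)$ on $E/T$. The map $\Spec\hO(B)\to\oT$ is flat and its image contains all closed points, so it is surjective. Hence $\alpha(E)$ has full support, by Proposition~\ref{P:formalcarrier}.

For fixed $\oT$, Lemma~\ref{L:locality} shows that $\alpha(E)$ does not depend on the rest of the linking. Let $T'\to T$ be a morphism of finite type, and take linkings of $E$ and $E_{T'}$ on $\oT$ and $\oT'$. After refining the coverings, both pull back to linkings of $E_{T'}$ on the schematic closure of $T'$ in $\oT'\times_A\oT$. The construction of $\theta$ commutes with these pull-backs. This proves that $\alpha(E)$ is independent of all choices and satisfies (F1). A linking of $E\amalg E'$ is also a linking of $E$ and of $E'$, which gives (F2).

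By Lemma~\ref{L:extension} we obtain a family $\alpha$ on $Y$. If $T$ lies over $A/\fm^{n+1}$, we can choose $\oT$ over this ring as well. Then $\hO(B)=\sO(B)$, and $\alpha(E)=\alpha_n(E)$ by (F1) and (F2) for $\alpha_n$.
\end{proof}

\subsection{Products of deformations}

\begin{theorem}\label{T:prod}
Let $A$ be a finitely generated $\Lambda$-algebra, $\alpha\in F(A)$, and $V\subseteq\Spec A$ an integral closed subscheme. Let $(u_i)_{i\geq1}$ be closed points of $V$ such that each proper closed subset of $V$ contains $u_i$ for only finitely many $i$. Let $A_i$ be a square-zero extension of $A$ by $\kappa(u_i)$, and let $\alpha_i\in F(A_i)$ lift $\alpha$. Let $A'$ be the fiber product of all the $A_i$ over $A$. Then some $\alpha'\in F(A')$ induces every $\alpha_i$.
\end{theorem}
\begin{proof}
Write $A=P/I$ with $P$ a polynomial algebra over $\Lambda$, and put $A_0=P/I^2$. Choose lifts $A_0\to A_i$ of $A_0\to A$. View a carrier of $\alpha$ as a closed subspace of $X_{A_0}$. By Corollary~\ref{C:thick} with $\nu=2$, one thickening $Y$ of it carries all the $\alpha_i$ after base change. Tensor products below are over $A_0$.

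Let $(T,E)$ be a mobile slice of $Y$. The ring $A'$ is an extension of $A$ by $M=\prod_i\kappa(u_i)$. By generic freeness, $\sO(T_V)$ is free over a dense affine open subset of $V$, which contains almost all $u_i$. So $\sO(T)\otimes M\to\prod_i\sO(T)\otimes\kappa(u_i)$ is injective. Since $T$ is flat, so is
\begin{equation}\label{E:inj}
\sO(T)\otimes A'\longrightarrow\textstyle\prod_i\sO(T)\otimes A_i.
\end{equation}
Let $c$ be a function on $\Gamma^\star(E/T)$, and let $c_i\in\sO(T)\otimes A_i$ be its value on $\alpha_i(E)$. We claim that $(c_i)$ lies in the image of~\eqref{E:inj}. Granting this, the $\alpha_i(E)$ glue to a zero cycle over $T_{A'}$. It has full support because $\alpha(E)$ does. Conditions (F1) and (F2) follow from injectivity, and Lemma~\ref{L:extension} gives $\alpha'$.

To prove the claim, lift the value of $c$ on $\alpha(E)$ to $\tilde c\in\sO(T)$, and put
\[\delta_i=c_i-\tilde c\in\sO(T)\otimes\kappa(u_i).\]
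We bound the poles of $\delta_i$ using a linking of $E$. Taking the $E$-part is a morphism from $\Gamma^\star(G_k/B)_{h_k}$ to $\Gamma^\star(E/T)$. The degrees of the $\alpha_i(G_k)$ are those of $\alpha(G_k)$, so only finitely many components of $\Gamma^\star(G_k/B)$ are involved. For some $N$, the pull-back of $h_k^N(c-\tilde c)$ extends to a function on these components.

Let $\varepsilon_i\in\sO(B)\otimes A_i$ be the value of this function on $\alpha_i(G_k)$. The image of $\varepsilon_i$ in $\sO(B)\otimes A$ is independent of $i$ and vanishes on $B_{h_k}$. After multiplying by a further power of $h_k$, it is zero. Then $\varepsilon_i$ comes from $\sO(B)\otimes\kappa(u_i)$. Thus, with $N$ independent of $i$, the function $h_k^N\delta_i$ agrees on $(B_{h_k})_{u_i}$ with a function on $B_{u_i}$.

The scheme $(B_\pi)_{u_i}$ is smooth and hence reduced. So $h_k^{N+1}\delta_i$ extends from all of $(B_\pi)_{u_i}$ to $B_{u_i}$. Some power $\pi^{N'}$ lies in the ideal generated by the $h_k^{N+1}$. Therefore $\delta_i$ is a section of $\sO(N'D)$ on the schematic closure of $T_{u_i}$ in $\oT$.

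Let $T^*$ be the schematic closure of $T_V$ in $\oT$. By generic flatness and generic base change, for almost all $i$ the closure of $T_{u_i}$ is $T^*_{u_i}$, and $H^0(T^*,\sO(N'D))$ commutes with base change to $u_i$. This module is finitely generated. Adding finitely many generators for the remaining $i$, we find $e_1,\dots,e_n\in\sO(T)$ such that $\delta_i=\sum_je_j\otimes a_{ij}$ for all $i$. Then $\tilde c+\sum_je_j\otimes(a_{ij})_i$ maps to $(c_i)$.
\end{proof}

\section{Representability by an algebraic space}\label{S:rep}

We use Artin's criterion in the form of \cite[Tag 07Y1]{SP}. It states that an \'etale sheaf on $\Lambda$-schemes is an algebraic space, locally of finite presentation, if the following conditions hold.
\begin{enumerate}
\item Its diagonal is representable.
\item It commutes with filtered colimits of rings.
\item The conclusion of Proposition~\ref{P:RS} holds for Artin local rings of finite type over $\Lambda$.
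\item Formal objects over complete noetherian local rings with residue field of finite type over $\Lambda$ are effective.
\item Its tangent spaces at fields of finite type over $\Lambda$ are finite-dimensional.
\item An object over a scheme of finite type that is versal at a closed point is versal at all nearby closed points.
\end{enumerate}
The fields in question are finite.

\begin{theorem}\label{T:main}
Let $X\to S$ be a separated morphism of algebraic spaces, locally of finite presentation. Then $\Chow_r(X/S)$ is an algebraic space, separated and locally of finite presentation over $S$.
\end{theorem}
\begin{proof}
We work under the standing assumption of \S\ref{S:def}. The functor $F$ is a sheaf by Lemma~\ref{L:sheaf}. Conditions (1)--(4) are Corollary~\ref{C:diag}, Propositions~\ref{P:limit} and~\ref{P:RS}, and Theorem~\ref{T:eff}. Corollary~\ref{C:diag} also gives separatedness.

\emph{Condition} (5). Suppose that $v_1,v_2,\dots$ are linearly independent tangent vectors at a point of $F(k)$. Theorem~\ref{T:prod}, with $V=\Spec k$, gives a family over $k\oplus\prod_ik$ inducing all of them. By Proposition~\ref{P:limit} it comes from $k\oplus M$ with $M$ finite-dimensional. Then all $v_i$ lie in the image of a linear map from the dual of $M$, a contradiction.

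\emph{Condition} (6). Let $A$ be finitely generated, and let $\alpha\in F(A)$ be versal at a closed point $u_0$. Suppose that $u_0$ lies in the closure of the set of closed points where $\alpha$ is not versal. Let $V$ be an irreducible component of this closure through $u_0$. It has only countably many closed subsets, so we can choose non-versal points $u_i\in V$ as in Theorem~\ref{T:prod}.

For each $i$ there are a small extension $R_i'\to R_i$ of Artin local rings with residue field $\kappa(u_i)$, a map $A\to R_i$ centered at $u_i$, and a lift $\beta_i\in F(R'_i)$ of $\alpha_{R_i}$ that is induced by no lift $A\to R'_i$. Put $A_i=A\times_{R_i}R'_i$. By Proposition~\ref{P:RS}, $\alpha$ and $\beta_i$ glue to $\alpha_i\in F(A_i)$. Let $\alpha'\in F(A')$ be given by Theorem~\ref{T:prod}. It descends to a finitely generated subalgebra $A''\subseteq A'$ that surjects onto $A$.

The fiber product $Q=\Spec A\times_F\Spec A''$ is an affine scheme of finite type, with a diagonal map $\sigma\colon\Spec A\to Q$. Versality at $u_0$ gives the infinitesimal lifting property for $Q\to\Spec A''$ at $\sigma(u_0)$, for Artin rings with residue field $\kappa(u_0)$. So this morphism is smooth at $\sigma(u_0)$ \cite[17.14.2]{EGA}, and hence at $\sigma(u_i)$ for large $i$. For such $i$ the map $\Spec R_i\to Q$ extends over the map $\Spec R'_i\to\Spec A''$. The extension gives a lift $A\to R'_i$ that induces $\beta_i$, a contradiction.
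\end{proof}

\section{Further properties of $\Chow_r(X/S)$}\label{S:further}

We now prove assertions (1)--(4) of the introduction.

\subsection{Zero cycles, sheaves and geometric points}

\begin{proposition}
$\Chow_0(X/S)=\coprod_d\Gamma^d(X/S)$.
\end{proposition}
\begin{proof}
For $r=0$, carriers are finite and slices are their open and closed subspaces after base change. A family on $Y$ is thus a single zero cycle with support $Y$. This gives an injection into $\coprod_d\Gamma^d(X/S)$. Each $\Gamma^d(X/S)$ is locally of finite presentation \cite[\S4.3]{R1}, so every point of it descends to a noetherian ring. There its image is a carrier.
\end{proof}

The next construction uses determinants of perfect complexes, in the manner of Knudsen and Mumford~\cite{KM}.

\begin{proposition}\label{P:sheaves}
Let $\sF$ be a finitely presented sheaf on $X_A$, flat over $A$, whose Fitting support $Y$ is a carrier. Let $Y^\circ\subseteq Y$ be the open set where the fibers of $\sF$ are Cohen--Macaulay. There is a unique family on $Y$ whose value on each slice $E\subseteq Y^\circ_T$ is the law $g\mapsto\det(g\mid\sF|_E)$.
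\end{proposition}
\begin{proof}
If $E\subseteq Y^\circ_T$, its equations form a regular sequence on the fibers of $\sF$. So $\sF|_E$ is locally free over $T$, and the determinant is a zero cycle with full support that commutes with base change.

The set $Y^\circ$ is fiberwise dense. A mobile slice $(T,E)$ therefore lies in $Y^\circ$ over a fiberwise dense open $T^\circ\subseteq T$. The module $\sF|_E$ is flat over $A$ and finitely presented over the smooth $A$-scheme $T$, so it is perfect over $T$ \cite[Tag 068X]{SP}. Let $g=\sum\sigma_jb_j$, with $b_j\in\sO(E)$ and variables $\sigma_j$. Then $1-\tau g$ is an automorphism of this perfect module over $\sO(T)[\sigma,\tau]/(\tau^n)$. Its determinant extends the coefficients of our law from $T^\circ$ to $T$, and the rank of the perfect module extends the degree.

By (D) we get a zero cycle over $T$, and (F1) and (F2) hold among mobile slices. The support is full because $E_{T^\circ}$ is dense in $E$. Apply Lemma~\ref{L:extension}.
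\end{proof}

\begin{proposition}\label{P:points}
Let $k$ be algebraically closed. The map sending $\sum m_iZ_i$ to the family of $\bigoplus\sO_{Z_i}^{m_i}$ is a bijection from the effective $r$-cycles on $X_k$ with proper support to $F(k)$.
\end{proposition}
\begin{proof}
Let $(Y,\alpha)$ be a family over $k$. Mobile slices have reduced bases. By (Z3) and Proposition~\ref{P:carrier}, we may therefore take $Y$ reduced. Any point $T\to Y$ in the smooth locus is a slice, and $\alpha$ assigns to it a positive multiple of itself. By (F1) the multiple is a constant $m_i$ on each component $Z_i$ of $Y$.

Apply Lemma~\ref{L:general} to the smooth locus, with $\ell=1$. It shows that universal slices with $W$ large are generically, \'etale locally, disjoint unions of such points. By (D) the $m_i$ determine $\alpha$. The family of $\bigoplus\sO_{Z_i}^{m_i}$ has exactly these multiplicities.
\end{proof}

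\subsection{Smooth cycles}
Let $\beta$ be a zero cycle on a finite $T$-scheme $E$. Put $b=\sum\sigma_jb_j$, where the $b_j$ generate the module $\sO(E)$ and the $\sigma_j$ are variables. Let $E^\beta\subseteq E$ be defined by the coefficients of $\chi_b(b)$. This variant of the Cayley--Hamilton ideal of~\cite{R1} is independent of the generators and commutes with base change. If $\beta$ is a section, then $E^\beta$ is that section.

The construction also commutes with disjoint sums. Indeed, a second summand multiplies $\chi_b(b)$ by a polynomial that is monic, up to sign, in a new variable, and this does not change the ideal of coefficients.

\begin{definition}
A family $\alpha$ is \emph{tight} if the following holds for every slice $(T,E)$ and every $n$. If a slice $E'$ over $T[\tau]/(\tau^n)$ reduces to $E$ and contains the pull-back of $E^{\alpha(E)}$, then $\alpha(E')$ is the pull-back of $\alpha(E)$.
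\end{definition}

For $E=[f]_z$, these $E'$ are the slices defined by $f+\sum_{j\geq1}\tau^jg_j$, where the entries of the $g_j$ lie in the ideal of $E^{\alpha(E)}$. This ideal surjects onto the corresponding ideal for a smaller carrier. So tightness does not depend on the carrier.

\begin{proposition}
The tight families form a closed subspace $\Chow_r^\flat(X/S)$ of $\Chow_r(X/S)$. It contains the families of Proposition~\ref{P:sheaves}, and in particular all geometric points. Let $\mathrm{Hilb}^{\mathrm{sm}}_r$ be the Hilbert space of smooth proper subspaces of relative dimension $r$. Then $\mathrm{Hilb}^{\mathrm{sm}}_r\to\Chow^\flat_r(X/S)$ is an open immersion.
\end{proposition}
\begin{proof}
Fix a slice $(T,E)$. Locally, the slices $E'$ for $E$ and its base changes are pull-backs of ones with generic coefficients, defined over rings $\sO(T)[\sigma,\tau]/(\tau^n)$. These rings are free over $\sO(T)$. So the requirement on $E$ and all its base changes defines a closed subscheme $C(E)\subseteq T$, and Proposition~\ref{P:closed} applies.

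For the family of a sheaf $\sF$ it suffices, by (D), to check the requirement for slices in $Y^\circ$. There the ideal of $E^{\alpha(E)}$ annihilates $\sF|_E$, by the Cayley--Hamilton theorem. Since $\tau$ is nilpotent, $f$ and $f+\sum\tau^jg_j$ generate the same submodule of $\sF[\tau]/(\tau^n)$ near $E$. The determinants therefore agree.

The last morphism is injective on geometric points by Proposition~\ref{P:points}. To see that it is \'etale, let $A$ be an Artin local ring with algebraically closed residue field. Let $\alpha$ be a tight family over $A$ whose closed fiber is a smooth subspace $Z_0$ with multiplicity one. We must show that $\alpha$ comes from a unique flat lifting of $Z_0$.

\'Etale locally on $X$, choose a tuple $x$ that is \'etale on $Z_0$. The slices defined by $x-t$ have degree one, so their zero cycles are sections. They form a closed subscheme $Y_x$ of the chart that lifts $Z_0$ and is \'etale over $\A^r_A$.

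Let $[f]_z$ be any slice of degree one over a strictly henselian Artin $A$-algebra. Let $p$ be the section $Y_x\cap V(f)$ at $z$. The tuples
\[(1-\tau)(x-x(p))+\tau f\]
vanish on $p$. They define a slice of degree one at $z$ over an open subset of the $\tau$-line that contains $0$ and $1$. By tightness its zero cycle equals $p$ to all orders at $\tau=0$, and hence everywhere by (D). Thus $\alpha[f]_z=p$.

It follows that $Y_x$ is the locus of the sections $\alpha[f]_z$ of degree one, and so does not depend on $x$. The $Y_x$ glue to a smooth lifting of $Z_0$. Its family agrees with $\alpha$ on slices of degree one, and hence on all slices by Lemma~\ref{L:general} and (D). Any flat lifting with family $\alpha$ is locally equal to $Y_x$, which gives uniqueness.
\end{proof}

\end{document}
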